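\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{notation}{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\vol}{\mathrm{vol}}

\title{Logarithmic Losses in Gromov's Distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine exactly which rational homotopy classes of a simply connected finite complex have distortion comparable to a power of the Lipschitz constant. Each nonzero $\alpha\in\pi_n(X)\otimes\Q$ has an algebraically defined depth $j$. If the leading term of $\alpha$ comes from the largest quotient of $H^*(X;\R)$ that embeds in a product of exterior algebras, then the distortion of $\alpha$ is $\Theta(L^{n+j})$. Otherwise it lies between $L^{n+j}/(\log L)^{\Gamma}$ and $L^{n+j}/(\log L)^{\gamma}$ for some $0<\gamma\le\Gamma$. No formality is assumed. In particular we identify all counterexamples to the strong form of Gromov's distortion conjecture. The main tool is a version of Manin's shadowing principle in which generators of depth at least two may be polynomially larger than pullbacks under a Lipschitz map.
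\end{abstract}

\section{Introduction}

In this paper we study how large a multiple of a homotopy class can be represented by an $L$-Lipschitz map, and we decide when the answer is a pure power of $L$. Throughout, $X$ is a compact simply connected Riemannian manifold, possibly with boundary. Every simply connected finite complex is Lipschitz homotopy equivalent to such a manifold, so the results apply to complexes too. Coefficients are real unless we say otherwise.

The \textit{distortion} of a nonzero class $\alpha\in\pi_n(X)\otimes\Q$ is the function
$$\delta_\alpha(L)=\sup\{k \;|\; k\alpha \text{ is the class of an $L$-Lipschitz map } S^n\to X\}.$$
We are interested in its growth, up to constant factors, as $L\to\infty$.

\begin{example}
The identity class of $S^2$ has distortion $\Theta(L^2)$. The Hopf class in $\pi_3(S^2)$ has distortion $\Theta(L^4)$, one power more than its dimension suggests \cite{G78}. The lower bound comes from following the Hopf map by an $O(L)$-Lipschitz self-map of $S^2$ of degree $L^2$.
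\end{example}

\begin{example}\label{exY}
Let $Y$ be $(\mathbb{CP}^2)^{\#4}\times S^2$ with an open ball removed, and let $\alpha\in\pi_5(Y)$ be the class of the boundary sphere. A Hopf-type integral gives $\delta_\alpha(L)=O(L^6)$, but Berdnikov and Manin \cite{BM} showed that $\delta_\alpha(L)=o(L^6)$. Elliott \cite{E1} relaxed the problem from maps of spheres to cycles in the loop space $\Omega Y$, and constructed cycles that achieve $L^6/\log L$.
\end{example}

We will show that every class in every $X$ behaves like one of these two examples: its distortion is either an integer power of $L$, or falls short of one by a factor between two powers of $\log L$. We also give an algebraic test that tells the cases apart.

\subsection{Relation to earlier work}

Gromov \cite{G78,G99} proposed that distortion is governed by rational homotopy theory. The following is the strong form of his conjecture, as formulated in \cite{BM,E1}.

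\begin{conjecture}[Gromov]\label{conj}
A class $\alpha\in\pi_n(X)\otimes\Q$ with nonzero Hurewicz image has distortion $\Theta(L^n)$. Every other nonzero class has distortion $\Omega(L^{n+1})$.
\end{conjecture}

Example \ref{exY} disproves this, which raises the question of where the conjecture holds and by how much it can fail. Polynomial upper bounds are available for all $X$, from minimal models \cite{M} or from iterated integrals \cite{E2}. The general lower bounds that we know of come from self-maps. Berdnikov and Manin \cite{BM} obtained sharp bounds for \textit{scalable} spaces, the formal spaces with optimally efficient self-maps.

The closest work to ours is that of Berdnikov, Guth and Manin \cite{BGM}. They proved that a formal space is scalable exactly when its cohomology embeds in a product of exterior algebras. They also proved that every formal space has self-maps that are efficient up to a power of $\log L$, and that the degree of a map to a closed formal non-scalable manifold must lose such a power. These results concern a space as a whole, and do not say which of its homotopy classes suffer a loss. Moreover, a non-formal space may have no useful self-maps at all.

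\subsection{Statement of results}

Write $H=H^*(X;\R)$. We recall the models of Halperin and Stasheff \cite{HS}. The algebra $H$ has a minimal model $(\Lambda V,d_0)$ with a second grading, $V=\bigoplus V^p_j$. Here $p$ is the degree, and we call $j\ge0$ the \textit{depth}. The differential $d_0$ lowers depth by one. The space $V_0$ is a minimal space of generators of $H$, and $d_0V_1$ is a minimal space of relations. The space $X$ itself has a \textit{filtered model}
$$\mu:(\Lambda V,D)\xrightarrow{\ \simeq\ }\Omega^*(X),\qquad D=d_0+d_1+d_2+\cdots,$$
in which $d_i$ lowers depth by $i+1$ and $\mu$ takes $V_0$ to representatives of the generators of $H$.

The groups $\pi_*(X)\otimes\R$ are the homology of the dual space $V^\vee$ under the dual of the linear part of $D$. So a class $\alpha\in\pi_n(X)\otimes\R$ is represented by cycles $a=\sum_i a_i$ with $a_i\in(V^n_i)^\vee$. The \textit{depth} of $\alpha\neq0$ is the largest $j$ for which some representative has $a_i=0$ for all $i<j$. The component $a_j$ of such a representative is a \textit{leading term} of $\alpha$. A class has depth zero exactly when its Hurewicz image is nonzero.

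Now let $I\subset H$ be the intersection of the kernels of all homomorphisms of graded algebras $H\to\Lambda^*\R^N$, over all $N$, and put $B=H/I$. Every functional on the indecomposables of degree $p$ gives a homomorphism to $\Lambda^*\R^p$, so $B$ has the same minimal generators as $H$. Hence $H\to B$ lifts to a map of bigraded models
$$\psi:(\Lambda V,d_0)\to(\Lambda W,d_0)$$
which is the identity on $V_0=W_0$. Let $E=\bigoplus_j E_j\subset(V^n)^\vee$ be the image of $(W^n)^\vee$ under the dual of the linear part of $\psi$. In other words, $E$ is the image of the $n$th homotopy group of the algebra $B$ in that of the algebra $H$.

\begin{definition}
A class is \textit{Euclidean} if it has a leading term that lies in $E$.
\end{definition}

\begin{thmx}\label{thma}
Let $X$ be compact and simply connected, and let $\alpha\in\pi_n(X)\otimes\Q$ be a nonzero class of depth $j$.
\begin{enumerate}
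\item If $\alpha$ is Euclidean, then $\delta_\alpha(L)=\Theta(L^{n+j})$.
\item If $\alpha$ is not Euclidean, then there are constants $0<\gamma\le\Gamma$ such that
$$\frac{L^{n+j}}{(\log L)^{\Gamma}}\lesssim\delta_\alpha(L)\lesssim\frac{L^{n+j}}{(\log L)^{\gamma}}.$$
\end{enumerate}
\end{thmx}

\begin{corollary}
The counterexamples to Conjecture \ref{conj} are precisely the non-Euclidean classes of depth one. If $H^*(X;\R)$ embeds in a product of exterior algebras, then every class has distortion $\Theta(L^{n+j})$, whether or not $X$ is formal.
\end{corollary}

For instance, the second statement applies whenever all cup products vanish, however many Massey products $X$ has.

In Example \ref{exY}, let $x_1,\dots,x_4,y$ be the standard generators of $H^2(Y)$. The wedge pairing on $\Lambda^2\R^4$ has signature $(3,3)$, so $x_1^2\in I$; this is the observation behind the counterexample in \cite{BM}. The class $\alpha$ is detected by the generator $v\in V_1$ with $d_0v=x_1^2y$. In $B$ this relation follows from $x_1^2=0$, so $\psi(v)$ is decomposable and $E$ vanishes on $v$. Thus $\alpha$ is not Euclidean. We do not determine the exact power of the logarithm, here or in general.

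The lower bounds in Theorem \ref{thma} rest on the following way of turning differential forms into maps. Here $\Omega^*_\flat$ denotes flat forms, which are recalled in Section \ref{setup}, and $v$ runs over a fixed bihomogeneous basis of $V$.

\begin{thmx}\label{thmb}
Let $f:S^n\to X$ be a map, let $L\geq1$, and let $\tau:(\Lambda V,D)\to\Omega^*_\flat(S^n)$ be a homomorphism that represents the real homotopy class of $f$. Suppose that for $v\in V^p_j$,
$$\|\tau(v)\|_\infty\le\begin{cases}L^p&\text{if } j=0,\\ L^{p+j-1}&\text{if } j\ge1.\end{cases}$$
Then $f$ is homotopic to a $CL$-Lipschitz map, where $C$ depends only on $n$, $X$ and the model.
\end{thmx}

Manin's shadowing principle \cite{M} gives this conclusion under the hypothesis $\|\tau(v)\|_\infty\le L^p$ for every generator. The extra room in Theorem \ref{thmb} is exactly what is needed to absorb the terms $d_1,d_2,\dots$ by which $X$ fails to be formal. It is essential for us that the conclusion contains no logarithm. The proof does incur logarithmic losses, on many scales, but we confine them to thin walls. We then remove them by precomposing with an almost $1$-Lipschitz map that is strongly contracting over the walls.

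\subsection{Outline of the paper}

Section \ref{setup} fixes notation, proves two elementary lemmas about algebraic homotopies, and states the results we quote. In Section \ref{secB} we prove Theorem \ref{thmb}. In Section \ref{secA} we deduce the lower bounds of Theorem \ref{thma} and then prove the upper bounds.

\section{Metric and algebraic setup}\label{setup}

A \textit{flat form} on a polyhedron $K$ is a bounded form with bounded exterior derivative, in the sense of Whitney \cite{W}; see also \cite{BM}. Flat forms make up a differential graded algebra $\Omega^*_\flat(K)$ that models $K$. They can be restricted to subpolyhedra without increasing the sup norm, and they can be glued along subpolyhedra. Pulling back a flat $p$-form by a $\lambda$-Lipschitz map multiplies its sup norm (the comass) by at most $\lambda^p$.

On $K\times[0,1]$, put $\K\omega=\int_0^t\iota_{\partial_t}\omega$. This operator is bounded in the sup norm. For closed $\omega$ it satisfies $d\K\omega=\omega-\omega_0$, where $\omega_0$ is the restriction to $t=0$, regarded as a form independent of $t$. Combining it with a linear contraction, we get the Poincar\'e lemma: on a cube or ball of diameter $s$, a closed form $\omega$ of positive degree has a primitive of norm $\lesssim s\|\omega\|_\infty$.

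Give $v\in V^p_j$ the \textit{weight} $w(v)=p+j$. Then $d_i$ lowers weight by $i$, so
$$D_\varepsilon=d_0+\varepsilon d_1+\varepsilon^2d_2+\cdots$$
is a differential for each $\varepsilon\ge0$. An \textit{$\varepsilon$-solution} on $K$ is a homomorphism $\tau:(\Lambda V,D_\varepsilon)\to\Omega^*_\flat(K)$. We say \textit{solution} when $\varepsilon=1$ and \textit{formal solution} when $\varepsilon=0$. A \textit{homotopy} is an $\varepsilon$-solution $\Phi$ on $K\times[0,1]$, with ends $\Phi_0$ and $\Phi_1$. For $\lambda>0$, the formula
$$(\lambda\cdot\tau)(v)=\lambda^{w(v)}\tau(v)$$
turns an $\varepsilon$-solution into a $\lambda\varepsilon$-solution.

All domains below have dimension at most $n+1$, so only finitely many generators are involved. We write $\|\tau\|=\max_v\|\tau(v)\|_\infty$. For $M\ge1$ and $\rho\ge0$, we call $\tau$ \textit{$(M,\rho)$-bounded} if
$$\|\tau(v)\|_\infty\le M^{w(v)}\rho^{\,j}\qquad\text{for all } j \text{ and all basis vectors } v\in V_j,$$
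where $0^0=1$. One should think of $M$ as a Lipschitz constant and of $\rho$ as the length scale down to which $\tau$ resembles a map. Pulling back by a $\lambda$-Lipschitz map with $\lambda\geq 1$ multiplies $M$ by at most $\lambda$.

\begin{notation}
The letter $C$ and all implied constants may depend on $X$, its model, $n$ and $\alpha$, and may change from line to line. In the same way, for $R\geq2$ the symbol $\ell(R)$ stands for a quantity of the form $(C\log R)^C$. We let $J\ge1$ be an upper bound for the depths of the generators of degree at most $n+1$. The volume form $\vol$ of a sphere has total integral one.
\end{notation}

The next two lemmas use the standard integration formulas for algebraic homotopies \cite{GM,M}.

\begin{lemma}\label{periods}
Let $0\le\varepsilon\le1$ and let $\tau$ be an $\varepsilon$-solution on $S^m$. There is a homotopy $\Phi$ from $\tau$ to $a(\tau)\,\vol$, for some $a(\tau)\in(V^m)^\vee$. Both $\Phi$ and $a(\tau)$ are polynomials in $(\tau,\varepsilon)$ that vanish at $\tau=0$, with coefficients that are bounded multilinear operators in the sup norm.
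\end{lemma}

\begin{proof}
Hodge theory gives a bounded linear operator $P$ with $\omega=dP\omega+(\int\omega)\vol$ for closed forms $\omega$ of positive degree. We define $\Phi$ by induction on depth. Given $v$, let $\omega=\tau(v)+(\K\Phi(D_\varepsilon v))|_{t=1}$. Then $d\omega=\Phi_1(D_\varepsilon v)$ is a constant multiple of $\vol$ and is exact, so it is zero. Put
$$\Phi(v)=\tau(v)+\K\Phi(D_\varepsilon v)-d(tP\omega),\qquad a(\tau)(v)=\textstyle\int\omega.\qedhere$$
\end{proof}

When $\varepsilon=1$, $a(\tau)$ is a cycle that represents the class of $\tau$ in $\pi_m(X)\otimes\R$. When $\varepsilon=0$ the model is minimal, so $a(\tau)$ is itself the homotopy class of $\tau$. In particular, a nullhomotopic formal solution $\tau$ on $S^m$ extends over the disc with norm $\lesssim\|\tau\|(1+\|\tau\|)^C$. The same holds for the minimal algebra $(\Lambda W,d_0)$.

\begin{lemma}\label{perturb}
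Let $\varepsilon,\varepsilon'\in[0,1]$ with $|\varepsilon-\varepsilon'|\le\eta\le1$.
\begin{enumerate}
\item Let $\Phi$ be a homotopy of $\varepsilon$-solutions and let $\tau'$ be an $\varepsilon'$-solution with $\|\tau'-\Phi_0\|\le\eta$. Then there is a homotopy $\Phi'$ of $\varepsilon'$-solutions that starts at $\tau'$ and satisfies $\|\Phi'-\Phi\|\lesssim\eta(1+\|\Phi\|)^C$. It is stationary on any subpolyhedron on which $\Phi$ is stationary.
\item Every $\varepsilon$-solution $\tau$ on the unit cube is within $C\eta(1+\|\tau\|)^C$ of an $\varepsilon'$-solution.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first part, define by induction on depth
$$\Phi'(v)=\Phi(v)+(\tau'-\Phi_0)(v)+\K\big(\Phi'(D_{\varepsilon'}v)-\Phi(D_\varepsilon v)\big).$$
The argument of $\K$ is closed, so $d\Phi'(v)=\Phi'(D_{\varepsilon'}v)$. The bound follows by induction. So does the last claim, because $\K$ kills stationary forms. For the second part, let $\tau'(v)$ be $\tau(v)$ plus the Poincar\'e primitive of $\tau'(D_{\varepsilon'}v)-\tau(D_\varepsilon v)$.
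\end{proof}

Finally, we state the results that we quote. A homomorphism from a minimal model to forms has \textit{dilatation} at most $L$ if it sends each basis generator of degree $p$ to a form of norm at most $L^p$.

\begin{theorem}[Shadowing principle, {\cite[Theorem 4.1]{M}}]\label{shadow}
Let $Z$ be a compact simply connected Riemannian manifold with boundary, with real minimal model $m_Z:\mathcal M_Z\to\Omega^*(Z)$. Let $\varphi:\mathcal M_Z\to\Omega^*_\flat(S^m)$ have dilatation at most $L$, where $L\geq1$, and suppose $\varphi\simeq f^*m_Z$ for some map $f$. Then $f$ is homotopic to an $O(L)$-Lipschitz map $g$, and $g^*m_Z$ is joined to $\varphi$ by a homotopy of dilatation $O(L)$.
\end{theorem}

\begin{remark}
The statement in \cite{M} is for smooth forms. To reduce to that case, run the construction of Lemma \ref{periods} with $P$ replaced by the chain homotopy of a de Rham regularization at a very small scale. This gives a homotopy from $\varphi$ to a smooth homomorphism, with dilatation $O(L)$.
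\end{remark}

\begin{theorem}[\cite{BGM,BM}]\label{formal}
Let $Z$ be as above, and suppose that $Z$ is formal.
\begin{enumerate}
\item For $L\geq2$, every nullhomotopic $L$-Lipschitz map $S^m\to Z$ has an $L\,\ell(L)$-Lipschitz nullhomotopy.
\item For all $q$ in some increasing geometric progression, $Z$ has a $q\,\ell(q)$-Lipschitz self-map $r_q$ that acts on each $H^p(Z)$ by $q^p$.
\item If $H^*(Z)$ embeds in a finite product of exterior algebras, then there is a homomorphism of algebras $H^*(Z)\to\Omega^*_\flat(Z)$ that takes each class to a representative.
\end{enumerate}
\end{theorem}

Part 1 is \cite[Theorem B]{BGM}, and part 2 is the main result of \cite[Section 3]{BGM}. Part 3 combines \cite[Theorem C]{BGM} with the characterization of scalability in \cite[Theorem A]{BM}.

\section{The proof of Theorem \ref{thmb}}\label{secB}

We need two tools. The first lowers the scale $\rho$ of a solution by a factor $R$, at the price of multiplying $M$ by $\ell(R)$. The second repays that price on a thin set.

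\subsection{Lowering the scale}

Choose a compact formal simply connected manifold with boundary $X_0$ that has the same rational cohomology ring as $X$. It has a minimal model $\mu_0:(\Lambda V,d_0)\to\Omega^*(X_0)$. We will use $X_0$ only as a source of formal solutions.

\begin{lemma}\label{multiples}
Let $\sigma$ be an $(M,\rho)$-bounded formal solution on $S^m$ with class $b=\sum b_i$. For every $i$ and every $t\in\R$, the class $tb_i$ is represented by a $(CM(1+|t|),\rho)$-bounded formal solution.
\end{lemma}

\begin{proof}
We can add two classes by pulling back along a pinch map, and negate a class by pulling back along a reflection. Each operation changes $M$ by a bounded factor. The class of $\lambda\cdot\sigma$ is $\sum_i\lambda^{m+i}b_i$. By the Vandermonde determinant, a fixed integer combination of these classes for $\lambda=1,\dots,J+1$ equals $Nb_i$ for some integer $N>0$. Now scale by $(|t|/N)^{1/(m+i)}$, and reflect if $t<0$.
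\end{proof}

\begin{lemma}\label{spheres}
For $R\ge2$, every $b\in(V^m)^\vee$ is the class of an $(\ell(R)(1+|b|),1/R)$-bounded formal solution on $S^m$.
\end{lemma}

\begin{proof}
Fix Lipschitz maps $g_k:S^m\to X_0$ that form a basis of $\pi_m(X_0)\otimes\R$. Take $r_q$ from Theorem \ref{formal} with $R\le q\lesssim R$. The formal solutions $\sigma_k=q^{-1}\cdot(r_q\circ g_k)^*\mu_0$ are $(\ell(R),1/R)$-bounded. By Lemma \ref{periods}, their classes have norm at most $\ell(R)$.

These classes are obtained from those of the $g_k$ by an automorphism of the minimal model that is the identity on cohomology. Such an automorphism is unipotent \cite[Section 6]{S}. So the classes of the $\sigma_k$ form a basis whose determinant does not depend on $q$. By Cramer's rule, the coefficients of $b$ in this basis are at most $\ell(R)|b|$. Apply Lemma \ref{multiples} and add the results.
\end{proof}

\begin{lemma}\label{cube}
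Let $R\ge2$, $0\le\varepsilon\le R^{-J}$ and $m\le n$. Let $\tau$ be a $(1,1)$-bounded $\varepsilon$-solution on $[0,1]^m$ whose restriction to the boundary is $(1,1/R)$-bounded. Then there is an $(\ell(R),1)$-bounded homotopy, stationary on the boundary, from $\tau$ to an $(\ell(R),1/R)$-bounded $\varepsilon$-solution.
\end{lemma}

\begin{proof}
For $m\le1$ we have $\tau=0$, so let $m\ge2$. First suppose $\varepsilon=0$. On the boundary sphere, $R\cdot\tau$ is nullhomotopic and has dilatation at most $R$. Theorem \ref{shadow} joins it, by a homotopy of dilatation $O(R)$, to $g^*\mu_0$ for some nullhomotopic $O(R)$-Lipschitz map $g$ to $X_0$. Contract $g$ using part 1 of Theorem \ref{formal}, and scale everything back by $R^{-1}$. The result is an $(\ell(R),1/R)$-bounded formal solution $\tau'$ on the cube with the same boundary values as $\tau$.

Together $\tau$ and $\tau'$ define a formal solution on $S^m$. Its class has norm at most $\ell(R)$, by Lemma \ref{periods}. Adding to $\tau'$ a sphere from Lemma \ref{spheres} makes this class zero and keeps $\tau'$ $(\ell(R),1/R)$-bounded. Now $\tau$, $\tau'$ and the stationary homotopy on the sides give a nullhomotopic formal solution on $\partial[0,1]^{m+1}$. It extends over $[0,1]^{m+1}$ with norm at most $\ell(R)$, and this extension is the homotopy we want.

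For general $\varepsilon$, part 2 of Lemma \ref{perturb} gives a formal solution $\tau^0$ within $O(\varepsilon)$ of $\tau$. Since $\varepsilon\le R^{-J}$, a fixed rescaling of $\tau^0$ satisfies the hypotheses. So $\tau^0$ has a homotopy $\Phi$ as in the statement. Part 1 of Lemma \ref{perturb} gives a homotopy of $\varepsilon$-solutions that starts at $\tau$, is stationary on the boundary, and lies within $\varepsilon\,\ell(R)\le R^{-J}\ell(R)$ of $\Phi$. Its far end is therefore $(\ell(R),1/R)$-bounded.
\end{proof}

\begin{lemma}\label{grid}
Let $K\subset\R^n$ be a finite subcomplex of a cubical grid of mesh $\rho$, let $A\subset K$ be a subcomplex, and let $2\le R\le\rho^{1/J}$. Let $\tau$ be a solution on $K$. For a closed cell $e$, let $M(e)$ be the least $M\geq1$ such that $\tau|_e$ is $(M,\rho)$-bounded and $\tau|_{e\cap A}$ is $(M,\rho/R)$-bounded. Then $\tau$ is homotopic rel $A$ to a solution that is $(\ell(R)M(e),\rho/R)$-bounded on every cell $e$.
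\end{lemma}

\begin{proof}
By induction on $\dim e$, we construct a homotopy on $e\times[0,\rho]$ that is $(\ell(R)M(e),\rho)$-bounded and whose far end satisfies the stated bound. On cells of $A$ it is stationary.

For any other cell, the homotopy is already given on $T=e\times\{0\}\cup\partial e\times[0,\rho]$. Every face $e'$ of $e$ has $M(e')\le M(e)$. So, with $M=\ell(R)M(e)$, the given solution is $(M,\rho)$-bounded on $T$ and $(M,\rho/R)$-bounded on $\partial T$. Identify $T$ with the unit cube by a dilation and a fixed bi-Lipschitz map, and scale the solution by $(CM\rho)^{-1}$. This gives an $\varepsilon$-solution that satisfies the hypotheses of Lemma \ref{cube}, with $\varepsilon=(CM\rho)^{-1}\le R^{-J}$.

Apply that lemma and undo the scalings. Then pull back along a $C$-Lipschitz map $e\times[0,\rho]\to T\times[0,\rho]$ that sends $T$ identically to $T\times\{0\}$ and sends $e\times\{\rho\}$ into $T\times\{\rho\}\cup\partial T\times[0,\rho]$. Each of the at most $n$ stages of the induction costs one factor $\ell(R)$.
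\end{proof}

\subsection{Crumpling the walls of a grid}

The \textit{walls} of the unit grid in $\R^n$ are the hyperplanes on which some coordinate is an integer. The next lemma is purely geometric. It is in the spirit of Nash--Kuiper corrugation: the preimage of a wall is so crumpled that it can map to the wall by a strong contraction.

\begin{lemma}\label{crumple}
For each $n$ there is a constant $C$ such that for every $0<\theta\le1/2$ there is a map $F:\R^n\to\R^n$ with the following properties:
\begin{enumerate}
\item $F$ is $(1+C\theta)$-Lipschitz and moves each point by at most $1$;
\item $F$ is locally $C\theta$-Lipschitz on the preimage of the open $\theta^C$-neighborhood of the walls.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Let $F'$ be the map for $\R^{n-1}$, and let $U\subset\R^{n-1}$ be the neighborhood in property 2, of width $\delta=\theta^C$. We first treat the single hyperplane $t=0$ in $\R^{n-1}\times\R$. The idea is to cross it a few cubes at a time, contracting those cubes while they are being crossed.

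Let $r_0=\sqrt n+2$, and let $N=\lceil 3r_0\theta^{-2}\rceil$. Color the unit cubes of $\R^{n-1}$ by their positions modulo $N$, with colors $1,\dots,P$, where $P=N^{n-1}$. Define $g_k:\R^{n-1}\to\R^{n-1}$ to be radial near the center of each cube of color $k$, and the identity elsewhere. The radial profile is $r\mapsto\theta r$ for $r\le r_0/\theta$, and then has slope $1+\theta$ until it meets the identity at $r=r_0/\theta^2$. Thus $g_k$ is $(1+\theta)$-Lipschitz, and is locally $\theta$-Lipschitz on the preimage of the $r_0$-balls about these centers.

Interpolate linearly to get a path of maps $g_s$, for $\frac12\le s\le P+\frac12$, that equals $g_k$ when $|s-k|\le\frac13$ and is the identity at both ends. Put $\phi_s=F'\circ g_s$ on this interval. Extend by linear interpolation so that $\phi_s$ is the identity for $s\le0$ and for $s\ge P+1$. Every $\phi_s$ is $(1+C\theta)$-Lipschitz, and $|\partial_s\phi_s|\lesssim N$.

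Choose an $O(P/\delta)$-Lipschitz function $u:\R^{n-1}\to[1,P]$ that equals the color outside $U$. Then
\begin{equation}\label{contract}
|s-u(\phi_s(x))|<\tfrac13\quad\Longrightarrow\quad\phi_s\text{ is $C\theta$-Lipschitz near }x.
\end{equation}
Indeed, for such $s$ we have $\phi_s=F'\circ g_s$. If $\phi_s(x)\in U$, then $F'$ contracts near $g_s(x)$. If not, then $\phi_s(x)$ lies in a cube of some color $k$ with $|s-k|<\frac13$. In that case $g_s=g_k$, and $g_k(x)$ is within $r_0$ of the center of the cube, so $g_k$ contracts near $x$.

Put $s=\theta t/N$ and $\eta=\theta\delta/P$. Let $h(t)$ be the odd function that equals $\eta s$ for $|s|\le P+2$, then has slope $1+\theta$ until it meets the identity, and is the identity from there on. Let $\chi(s)$ be a piecewise linear cutoff equal to $1$ for $|s|\le P+1$ and to $0$ for $|s|\ge P+2$. Define
$$\Psi(x,t)=\big(\phi_s(x),\ h(t)-\eta\,\chi(s)\,u(\phi_s(x))\big).$$
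Where $|s|\le P+2$, every partial derivative of $\Psi$ other than $\partial_x\phi_s$ is $O(\theta)$. Elsewhere $\Psi(x,t)=(x,h(t))$. So $\Psi$ is $(1+C\theta)$-Lipschitz. If the last coordinate of $\Psi(x,t)$ is less than $\eta/3$ in absolute value, then $|s|<P+1$ and \eqref{contract} applies. Hence $\Psi$ is locally $C\theta$-Lipschitz at such points. Finally, $\Psi$ is the identity for $|t|\ge\theta^{-C}$, it moves points by at most $\theta^{-C}$, and $\eta\geq\theta^C$.

Now shrink $\Psi$ and place a copy on each wall $x_k\in\mathbb Z$. For any $b\le1/4$ this gives a $(1+C\theta)$-Lipschitz map $\Psi_k$ that moves points by at most $b$. It contracts on the preimage of the $b\theta^{C'}$-neighborhood of these walls, for a constant $C'\geq 1$. Use $b_1=1/4$ for $\Psi_1$ and $b_{k+1}=b_k\theta^{C'}/4$ for $\Psi_{k+1}$, and let $F=\Psi_n\circ\dots\circ\Psi_1$. If $F(x)$ is within $b_{n+1}$ of a wall $x_k\in\mathbb Z$, then $\Psi_k\circ\dots\circ\Psi_1(x)$ is within $b_{k+1}+\dots+b_{n+1}<b_k\theta^{C'}$ of it. So $F$ is $C\theta$-Lipschitz near $x$.
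\end{proof}

\subsection{The construction}

\begin{proof}[Proof of Theorem \ref{thmb}]
We may increase $L$ to a large power of two. Pull $\tau$ back to $Q=[0,L]^n$ by an $O(1/L)$-Lipschitz map of degree one that collapses $\partial Q$. We get a solution, still called $\tau$, that vanishes on $\partial Q$ and satisfies
$$\|\tau(v)\|_\infty\lesssim1\ \text{ in depth }j\le1,\qquad\|\tau(v)\|_\infty\lesssim L^{j-1}\ \text{ in depth } j\ge2.$$
We will replace it by a solution on $\R^n$ in the same class that has norm $O(1)$ and is supported in a cube of side $O(L)$. Transplanted to the unit sphere and restricted to a minimal model, that solution has dilatation $O(L)$. Theorem \ref{shadow} then finishes the proof.

Fix a small $\kappa>0$ and a large constant $\rho_*$. Put $\rho_{-1}=\rho_0=L$, and let $\rho_{i+1}$ be the largest power of two not exceeding $\rho_i^{1-\kappa}$. Stop at the first index $N$ with $\rho_N\le\rho_*$. We choose $\kappa$ and then $\rho_*$ so that, for $1\le i\le N$ and $2\le j\le J$,
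\begin{equation}\label{scales}
4\le\rho_{i-1}/\rho_i\le\rho_{i-1}^{1/J},\qquad(\rho_{i-1}/\rho_i)^n\,\rho_{i-2}^{\,j-1}\lesssim\rho_i^{\,j}.
\end{equation}
The second inequality can be arranged because $j-1<j$. This is where we use the form of the hypothesis.

Let $G_0=Q$. Given $G_{i-1}$, which is a union of cubes of side $\rho_{i-1}$, remove from each of these cubes its boundary layer of cubes of side $\rho_i$. Call the union of the removed closed cubes $T_i$, and call the union of the remaining ones $G_i$. Thus $Q=T_1\cup\dots\cup T_N\cup G_N$. The construction has three steps.

\medskip
\textit{Step 1: pushing the large forms into the walls.} We homotope $\tau$, without changing it in depths $0$ and $1$, so that it is $(C,\rho_i)$-bounded on each $T_i$ and has norm $O(1)$ on $G_N$.

Suppose inductively that $\|\tau(v)\|_\infty\lesssim\rho_{i-2}^{j-1}$ on $G_{i-1}$ in every depth $j\ge2$. Let $e$ be one of the cubes of $G_{i-1}$, and write $s=\rho_{i-1}$ for its side. Define a new solution $\tau'$ on $e$. In depths $0$ and $1$ it equals $\tau$, and in higher depth $\tau'(v)$ is the Poincar\'e primitive of $\tau'(Dv)$. For $v$ of depth $j\ge2$, the depths $j_k$ of the factors in any monomial of $Dv$ satisfy
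\begin{equation}\label{monomial}
\textstyle\sum_k\max(j_k-1,0)\le j-2,
\end{equation}
because their sum is at most $j-1$. By induction on depth, $\|\tau'(v)\|_\infty\lesssim s^{j-1}$. The constants depend only on the bounds in depths $0$ and $1$, so they do not accumulate as $i$ grows.

We join $\tau$ to $\tau'$ by a homotopy $\Phi$ on $e\times[0,s]$ that is stationary in depths $0$ and $1$. In higher depth, put
$$\Phi(v)=\tau(v)+\K\Phi(Dv)+d\big(\tfrac ts\,c(v)\big),$$
where $c(v)$ is the Poincar\'e primitive of the closed form $\tau'(v)-\tau(v)-(\K\Phi(Dv))|_{t=s}$. Since $s\le\rho_{i-2}$, inequality \eqref{monomial} gives $\|\Phi(v)\|_\infty\lesssim\rho_{i-2}^{j-1}$.

Take a $1/\rho_i$-Lipschitz function $\chi:e\to[0,1]$ that equals $0$ on $\partial e$ and $1$ on $e\cap G_i$. Replace $\tau|_e$ by the pullback of $\Phi$ under $x\mapsto(x,s\chi(x))$. The new solution is homotopic to the old one rel $\partial e$, and is unchanged in depths $0$ and $1$. It equals $\tau'$ on $e\cap G_i$, which continues the induction. On $e\cap T_i$, its forms of depth $j\ge2$ have norm $\lesssim(s/\rho_i)^n\rho_{i-2}^{j-1}$, which is $\lesssim\rho_i^j$ by \eqref{scales}. At the last stage $\rho_{N-1}=O(1)$, so the solution has norm $O(1)$ on $G_N$.

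\medskip
\textit{Step 2: lowering the scale inside the walls.} For $i=1,\dots,N-1$ in turn, apply Lemma \ref{grid} to $K=T_1\cup\dots\cup T_i$, with mesh $\rho_i$ and $R=\rho_i/\rho_{i+1}$. Take $A$ to be the frontier of $K$ in $\R^n$. It lies in $\partial Q\cup T_{i+1}\cup\dots\cup T_N\cup G_N$, where the solution has not changed since Step 1 and so is $(C,\rho_{i+1})$-bounded.

At the end, the solution on $T_i$ is $(M_i,1)$-bounded, where $M_i=C\prod_{k=i}^{N-1}\ell(\rho_k)$. This product has $O(1+\log\log\rho_i)$ factors, each at most $\ell(\rho_i)$. Consequently
\begin{equation}\label{loss}
M_i=O(\rho_i^{\,c})\qquad\text{for every fixed }c>0.
\end{equation}
Extend the solution by zero to all of $\R^n$.

\medskip
\textit{Step 3: crumpling.} Let $F_i$ be the map of Lemma \ref{crumple}, dilated to fit the grid of mesh $\rho_{i-1}$. Choose its parameter $\theta_i$ so that it contracts over the $4\rho_i$-neighborhood of the walls of that grid. Then $\theta_i\lesssim\rho_i^{-c_0}$ for a fixed $c_0>0$, and $\theta_i\le1/2$ if $\rho_*$ is large. Put
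$$F=F_N\circ\dots\circ F_1.$$
Since $\sum\theta_i=O(1)$, the product of the Lipschitz constants of the $F_i$ is $O(1)$.

Suppose $F(x)\in T_i$, with $i$ as small as possible. The maps $F_{i+1},\dots,F_N$ move a point by a total of at most $\rho_i+\rho_{i+1}+\dots\le2\rho_i$. So $F_i\circ\dots\circ F_1(x)$ is within $3\rho_i$ of a wall of the grid of mesh $\rho_{i-1}$. Hence $F$ is $O(\theta_i)$-Lipschitz near $x$. There $F^*\tau$ has norm $\lesssim\theta_iM_i^C$, which is $O(1)$ by \eqref{loss}. If $F(x)$ lies in no $T_i$, then $\tau$ itself has norm $O(1)$ near $F(x)$.

Thus $\|F^*\tau\|=O(1)$. The map $F$ moves points by at most $2L$, so $F^*\tau$ is supported in a cube of side $5L$ and represents the same class as $\tau$.
\end{proof}

\section{The proof of Theorem \ref{thma}}\label{secA}

\subsection{The lower bounds}

We first show that the classes in $E$ are represented by forms that satisfy the relations of $H$ pointwise. We would like to apply Theorem \ref{formal} to a space with cohomology $B$, but the ideal $I$ need not be defined over $\Q$. We get around this with a variant of Weil's restriction of scalars.

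\begin{lemma}\label{strict}
Every $b\in E$ is the class of a formal solution on $S^n$ that vanishes on all generators of positive depth.
\end{lemma}

\begin{proof}
Let $N$ be the top degree of $H$. A nonzero $p$-form stays nonzero on some $p$-plane, so homomorphisms to $\Lambda^*\R^N$ suffice to define $I$. These homomorphisms are the real points of a variety over $\Q$, and the points with algebraic coordinates are dense among them. So there are a number field $\mathbb F\subset\R$ and a homomorphism
$$\varphi:H^*(X;\Q)\to(\Lambda^*\mathbb F^N)^r$$
whose real extension has kernel $I$. We identify $B$ with the image of this extension.

Let $U$ be $\mathbb F^N$ regarded as a rational vector space. Then $U\otimes\mathbb C=\bigoplus_\iota\mathbb C^N_\iota$, where $\iota$ runs over the embeddings $\mathbb F\to\mathbb C$. Let $\varphi^\iota(h)\in(\Lambda^*\mathbb C^N_\iota)^r$ be obtained by applying $\iota$ to the coefficients of $\varphi(h)$. For $c\in\mathbb F$ and a rational class $h$ of positive degree, the element
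$$\textstyle\sum_\iota\iota(c)\,\varphi^\iota(h)$$
is Galois invariant, so it lies in $(\Lambda^*U)^r$. Let $A$ be the unital $\Q$-algebra that these elements generate.

As $c$ runs over a basis of $\mathbb F$, the matrix $(\iota(c))$ is invertible. So $A\otimes\mathbb C$ contains every $\varphi^\iota(h)$. Taking $\iota$ to be the given real embedding shows that $B\subset A\otimes\R$. Projection onto the summand of that embedding sends the displayed generator to $c\,\varphi(h)\in B$. So $B$ is a retract of $A\otimes\R$.

The algebra $A$ is finite-dimensional and connected, and $A^1=0$. It is therefore the rational cohomology of a compact formal simply connected manifold with boundary $Z$. By construction it embeds in a product of exterior algebras, so Theorem \ref{formal} gives a quasi-isomorphism $A\otimes\R\to\Omega^*_\flat(Z)$. Each Lipschitz map $g:S^n\to Z$ now gives a formal solution
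$$\Lambda V\xrightarrow{\ \psi\ }\Lambda W\to B\to A\otimes\R\to\Omega^*_\flat(Z)\xrightarrow{\ g^*\ }\Omega^*_\flat(S^n)$$
that vanishes in positive depth. Because $B$ is a retract, the map $\pi_n(Z)\otimes\R\to(W^n)^\vee$ is onto. So the classes of these solutions span $E$, and Lemma \ref{multiples} with $\rho=0$ completes the proof.
\end{proof}

Now let $\alpha$ have depth $j$, and let $a=a_j+a_{j+1}+\cdots$ represent it. If $\alpha$ is Euclidean, choose $a$ with $a_j\in E$. Let $k$ be a large integer such that $k\alpha$ is the class of a map, which holds for all multiples of some fixed integer. Define $L$ by $k=L^{n+j}$.

There is an $(M,1/L)$-bounded formal solution $\sigma$ of class $a_j$. In the Euclidean case, Lemma \ref{strict} gives one with $M=O(1)$. In general, Lemma \ref{spheres} gives one with $M=\ell(L)$. By Lemma \ref{periods}, there is a homotopy of formal solutions from $a_j\vol$ to $\sigma$ with norm $\lesssim M^C$.

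Since $a$ is a cycle, $ka\,\vol$ is a solution, and it represents $k\alpha$. Its rescaling
$$L^{-1}\cdot(ka\,\vol)=(a_j+L^{-1}a_{j+1}+\cdots)\,\vol$$
is a $1/L$-solution within $O(1/L)$ of $a_j\vol$. By Lemma \ref{perturb}, it is homotopic to a $1/L$-solution $\sigma'$ with $\|\sigma'-\sigma\|\lesssim M^C/L$. So $\sigma'$ has norm $\lesssim M^C$ in depth zero, and norm $\lesssim M^C/L$ in every positive depth.

The solution $L\cdot\sigma'$ therefore represents $k\alpha$ and satisfies the hypothesis of Theorem \ref{thmb} with $CM^CL$ in place of $L$. Hence $k\alpha$ has an $O(M^CL)$-Lipschitz representative. This proves the lower bound in both parts of Theorem \ref{thma}.

\subsection{The upper bounds}

Let $f:S^n\to X$ be $L$-Lipschitz, with $L$ large. At the cost of a constant factor, we may assume that $f$ is constant on the lower hemisphere. Identify the upper hemisphere with the unit ball, so that $f$ also extends by a constant to $\R^n$. Then $\tau=L^{-1}\cdot f^*\mu$ is a $1/L$-solution with
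\begin{equation}\label{normalized}
\|\tau(v)\|_\infty\lesssim L^{-i}\qquad\text{for }v\in V_i.
\end{equation}
The next lemma says that the classes in $I$ are small on average. Its proof follows the strategy of \cite[Section 2]{BGM} for degrees: find a scale at which the forms are nearly constant, and apply pointwise algebra there.

\begin{lemma}\label{small}
There is a $\gamma>0$ with the following property. If $h\in\Lambda V_0$ has positive degree and its class lies in $I$, then $\tau(h)$ has a primitive on the unit ball of norm $O((\log L)^{-\gamma})$.
\end{lemma}

\begin{proof}
Let $P_t$ be convolution with the Gaussian of variance $t^2$. For a bounded closed form $\omega$, the difference $\omega-P_t\omega$ has a primitive of norm $\lesssim t\|\omega\|_\infty$. Also $\|P_t\,d\xi\|_\infty\lesssim\|\xi\|_\infty/t$.

Let $u_t=P_t(\tau|_{V_0})$. This is a bounded function from $\R^n$ to the space of graded linear maps $V_0\to\Lambda^*\R^n$, and each $q\in\Lambda V_0$ defines a polynomial on that space. Replacing factors one at a time shows that $P_t\tau(q)-q(u_t)$ has a primitive of norm $O(t)$.

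Fix a point $x$ and put $r=L^{-1/2}$. Let $x_t$ be the position at time $r^2-t^2$ of a Brownian motion started at $x$. As $t$ decreases, $u_t(x_t)$ is a bounded martingale. Consider the scales $r(\log L)^{-i}$ that lie between $r$ and $1/L$. There are about $\log L/\log\log L$ of them. Since martingale increments are orthogonal, two consecutive scales $s>t$ satisfy
$$\mathbb E\,|u_t(x_t)-u_s(x_s)|\lesssim(\log L)^{-1/3}.$$
Applying $P_{\sqrt{s^2-t^2}}$ to $P_t\tau(q)-q(u_t)$ gives
$$P_s\tau(q)(x_s)=\mathbb E\big[q(u_t(x_t))\,\big|\,x_s\big]+O(t/s).$$
Writing $u=u_s(x_s)$, we conclude that for each fixed $q$,
\begin{equation}\label{mult}
\mathbb E\,|P_s\tau(q)(x_s)-q(u)|\lesssim(\log L)^{-1/3}.
\end{equation}

If $q=d_0v$ with $v\in V_1$, then $\tau(q)=d\tau(v)$, so $\|P_s\tau(q)\|_\infty\lesssim1/(Ls)\le1/\log L$. By \eqref{mult}, these relations satisfy $\mathbb E|q(u)|\lesssim(\log L)^{-1/3}$. Their common zeros are exactly the homomorphisms $H\to\Lambda^*\R^n$, and $h$ vanishes at all of them. The \L ojasiewicz inequality \cite[Section 2.6]{BCR} gives some $0<\nu\le1$ with
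$$|h(u)|\lesssim\Big(\sum_{v\in V_1}|(d_0v)(u)|\Big)^{\nu}$$
on bounded sets. One value of $\nu$ works for every $h$, since only degrees up to $n$ matter. By Jensen's inequality and \eqref{mult},
$$|P_r\tau(h)(x)|\le\mathbb E\,|P_s\tau(h)(x_s)|\lesssim(\log L)^{-\nu/3}.$$
This holds for every $x$. Now add the Poincar\'e primitive of $P_r\tau(h)$ to a primitive of $\tau(h)-P_r\tau(h)$ of norm $O(r)$.
\end{proof}

\begin{lemma}\label{near}
We have $|a(\tau)|\lesssim1$ and $\operatorname{dist}(a(\tau),E)\lesssim(\log L)^{-\gamma}$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{normalized} and Lemma \ref{periods}. For the second, write $\eta=(\log L)^{-\gamma}$. We construct a homomorphism $\sigma:(\Lambda W,d_0)\to\Omega^*_\flat(S^n)$, beginning on the upper hemisphere.

On $W_0=V_0$ put $\sigma=\tau$. For $z\in W_1$ the class of $d_0z$ lies in $I$, so Lemma \ref{small} lets us choose $\sigma(z)$ of norm $O(\eta)$. For $z$ of greater depth, every monomial of $d_0z$ contains a generator of positive depth. So $\sigma(d_0z)$ is a closed form of norm $O(\eta)$, and we let $\sigma(z)$ be its Poincar\'e primitive.

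On the equator $\tau$ vanishes, so there $\sigma$ has norm $O(\eta)$. It is also nullhomotopic there, since it extends over the upper hemisphere. By the comment after Lemma \ref{periods}, it extends over the lower hemisphere with norm $O(\eta)$.

Now $\sigma\circ\psi$ is a formal solution whose class lies in $E$. Since $\psi$ preserves depth, \eqref{normalized} gives $\|\sigma\circ\psi-\tau\|\lesssim\eta$. By Lemma \ref{periods}, $a$ is a Lipschitz function of $(\tau,\varepsilon)$ on bounded sets. Hence $|a(\tau)-a(\sigma\circ\psi)|\lesssim\eta+1/L$.
\end{proof}

Suppose finally that $[f]=k\alpha$, where $\alpha$ has depth $j$. Scaling the homotopy of Lemma \ref{periods} by $L$ shows that $k\alpha$ is represented by the cycle $\sum_iL^{n+i}a(\tau)_i$.

Let $S\subset(V^n)^\vee$ be the sum of the space of boundaries and the spaces $(V^n_i)^\vee$ with $i>j$. By the definition of depth, a representative of $\alpha$ does not lie in $S$. So there is a linear functional $\beta$ that vanishes on $S$ and takes the value $1$ on every representative of $\alpha$. By Lemma \ref{near},
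$$k=\sum_{i\le j}L^{n+i}\beta(a(\tau)_i)=L^{n+j}\beta(a(\tau)_j)+O(L^{n+j-1})=O(L^{n+j}).$$

If $\alpha$ is not Euclidean, then its representatives do not lie in $S+E_j$ either. In that case we can choose $\beta$ to vanish on $E_j$ as well. Lemma \ref{near} then gives $|\beta(a(\tau)_j)|\lesssim(\log L)^{-\gamma}$, and so $k\lesssim L^{n+j}(\log L)^{-\gamma}$. This completes the proof of Theorem \ref{thma}. \qed

\end{document}
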